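# A universal min–max formula for Fisher–KPP propagation in arbitrary media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the solution of a KPP equation with arbitrary bounded space-time coefficients through a min–max of the action of its linearization. The error in $\log u(T,x)$ is $O(\sqrt{T\log T})$, and the exponent $1/2$ is optimal. The method gives homogenization in every space-time stationary ergodic medium, with no mixing assumption and no smallness of the drift. We show that this fails for pushed fronts. We also determine the invasion shape of shifting habitats with arbitrary profile, codimension and stationary background, and we prove the min–max conjecture of Lam, Nadin and Yu.

## 1. Setting and earlier work

Consider
$$u_t=\mathcal Lu+f(t,x,u)\quad(t>0,\ x\in\mathbb R^d),\qquad u(0,\cdot)=u_0.\tag{1}$$
A *medium* is a measurable triple $(A,b,r)$ on $\mathbb R^{1+d}$ with $A$ symmetric, $K^{-1}I\le A\le KI$ and $|b|,|r|\le K$. The operator is
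$$\mathcal L=\nabla\cdot(A\nabla)+b\cdot\nabla\qquad\text{or}\qquad \mathcal L=\operatorname{tr}(AD^2)+b\cdot\nabla .$$
In the second case we take $A$ uniformly continuous, so that (1) is well posed. No estimate depends on the modulus of continuity.

The reaction is measurable, uniformly Lipschitz in $u\in[0,1]$, and satisfies
$$f(t,x,1)\le0,\qquad (r(t,x)-\psi(u))\,u\le f(t,x,u)\le r(t,x)\,u,$$
where $\psi\le K$ is nondecreasing and $\psi(0+)=0$. The rate $r$ may change sign. The datum is continuous, with $0\le u_0\le1$ and $u_0\not\equiv0$.

KPP fronts are pulled by the linearized equation $v_t=\mathcal Lv+rv$. Yet in heterogeneous media $v$ and $u$ can spread at different speeds [Z1, Remark 5]. The basic question is how exactly the linear equation determines the invaded region. The best previous answers are the following.

* **Slowly varying media.** Freidlin [F] and Evans–Souganidis [ES] obtained min–max and stopping-game formulas for continuous, slowly varying coefficients. See [BC] for discontinuous coefficients.
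* **General media.** Berestycki, Hamel and Nadin [BHN, BN] gave inner and outer bounds on the invaded region. The bounds of [BN] agree for important classes, such as almost periodic media, but not in general. Zlatoš [Z1] proved that the leading-order dynamics depend on $f$ only through $r$, by comparison with another nonlinear equation. He assumes
$$A\ge\lambda I,\qquad \|b\|_\infty^2<4\lambda\inf r.\tag{2}$$
* **Random media.** Nolen–Xin [NX] treated the Laplacian with an incompressible random drift and a homogeneous reaction. Zlatoš [Z2] treated time-periodic media. For general space-time stationary media, Zhang–Zlatoš [ZZ] proved almost sure homogenization under (2) and uniform mixing in time at a polynomial rate. For viscous Hamilton–Jacobi equations with the Laplacian, see [KV].
* **Shifting habitats** (surveyed in [LWY]). Non-monotone profiles were treated for $d=1$ in [GGM, LNY], and [LNY, §2.5] conjectured a min–max formula for the rate function. Tao–Li–Ruan [TLR] proved that formula for a single monotone planar transition. For that case they also computed the invasion shape in every dimension.

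## 2. Results

Let $P_{s,t}$ be the solution operator of $v_t=\mathcal Lv+rv$. Define the *linear action*
$$a^\eta(s,y;t,x)=-\log P_{s,t}\mathbf 1_{B_\eta(y)}(x),\qquad a=a^1 .$$
Constants $C$ depend only on $d$ and $K$ unless indicated otherwise. So does the exponent $\alpha\in(0,1)$, which comes from Lemma 1.

### 2.1 The formula

Fix $T$ and an integer $1\le n\le T/2$. Put $h=T/n$, $t_j=jh$ and $\eta=T^{-1/\alpha}$. For points $y_1,\dots,y_n$ let
$$a_1=-\log P_{0,h}u_0(y_1),\qquad a_j=a^\eta(t_{j-1},y_{j-1};t_j,y_j)\quad(j\ge2),$$
and set
$$W_n(T,x)=\inf_{y_1,\dots,y_{n-1};\ y_n=x}\ \max_{0\le k\le n}\ \sum_{j>k}a_j .$$
This quantity involves only the linear equation.

**Theorem 1.** *(a) Let $T\ge T_0(d,K)$ and $w=-\log u(T,x)$. If $\min(w,W_n)\le T^2$, then for every $\delta\in(0,1)$*
$$W_n-Cn\log T\le w\le W_n+C(h+n)+\log(1/\delta)+T\psi(\delta).\tag{3}$$
*In particular, if $\psi(u)\le K/|\log u|$ and $n=\lceil\sqrt{T/\log T}\,\rceil$, then*
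$$|w-W_n|\le \mathcal E_T:=C\sqrt{T\log T}.\tag{4}$$

*(b) For $d=1$ and a suitable $K$, there are arbitrarily large $T$ and two media, labelled $\pm$, with these properties:*

* *$P^\pm_{s,t}\le CT^4P^\mp_{s,t}$ for all $0\le s<t\le T$;*
* *for $f=ru-Ku^2$ and a common datum, $\log u^-(T,0)-\log u^+(T,0)\ge\sqrt T/C$.*

By (a), knowing the linear kernel up to polynomial factors determines $\log u$ up to $O(\sqrt{T\log T})$. By (b), no formula based on that information can improve the exponent $1/2$.

Theorem 1 also locates the front. Under the hypotheses of [Z1, Theorem 1.1], which include (2), inequality (2.19) there gives $u(T+s,x)\ge\min\{e^{\kappa s}u(T,x),\,1-o(1)\}$ as $s\to\infty$, for some $\kappa>0$. So for each $\theta\in(0,1)$ and large $T$, (4) yields
$$\{u(T,\cdot)\ge\theta\}\subset\{W_n(T,\cdot)\le2\mathcal E_T\}\subset\{u(T+3\mathcal E_T/\kappa,\cdot)\ge\theta\}.$$
These inner and outer bounds match up to a time shift $O(\sqrt{T\log T})$ in every such medium.

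### 2.2 All scaling limits

Let $u_\varepsilon$ solve (1). The medium, reaction and datum may depend on $\varepsilon$, with $K$ and $\psi$ fixed. For space-time points $Y,Z$, with $Y$ earlier than $Z$, put
$$u^\varepsilon(Z)=u_\varepsilon(Z/\varepsilon),\qquad w^\varepsilon=-\varepsilon\log u^\varepsilon,\qquad S^\varepsilon(Y;Z)=\varepsilon\, a(Y/\varepsilon;Z/\varepsilon).$$
We assume that the data concentrate on a nonempty closed set $G$, in the following sense:

* $u^\varepsilon(0,\cdot)$ is supported in an $o(1)$-neighbourhood of $G$;
* for some $\nu>0$ and each $y\in G$, there are $y_\varepsilon\to y$ with $u_\varepsilon(0,\cdot)\ge\nu$ on $B_\nu(y_\varepsilon/\varepsilon)$.

A fixed compactly supported datum corresponds to $G=\{0\}$.

**Theorem 2.** *(a) Every sequence $\varepsilon\to0$ has a subsequence along which $S^\varepsilon$ converges locally uniformly to a continuous function $S$.*

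*(b) Along any such subsequence, $w^\varepsilon$ converges locally uniformly in $\{t>0\}$ to*
$$W(t,x)=\min_{\substack{\gamma\in H^1([0,t])\\ \gamma(0)\in G,\ \gamma(t)=x}}\ \max_{0\le\sigma\le t}\int_\sigma^tL(s,\gamma,\dot\gamma)\,ds,\tag{5}$$
*where $L(t,x,v)=\liminf_{h\downarrow0}h^{-1}S(t,x;t+h,x+hv)$.*

*(c) Consequently $u^\varepsilon\to0$ locally uniformly in $\{W>0\}$. Let $U\subset\{W=0\}$ be open, with $r\ge r_0>0$ on $U/\varepsilon$ for small $\varepsilon$. Then $\liminf u^\varepsilon>0$ locally uniformly in $U$. If also $f\ge f_0(u)$ there, with $f_0$ Lipschitz and positive on $(0,1)$, then $u^\varepsilon\to1$ locally uniformly in $U$.*

### 2.3 Stationary media

Let $\Sigma\subset\mathbb R^{1+d}$ be a linear subspace. A jointly measurable random medium $m=(A,b,r)$ is *$\Sigma$-stationary* if $m(Z+Y,\omega)=m(Z,\mathsf T_Y\omega)$ for a measurable, measure-preserving action $(\mathsf T_Y)_{Y\in\Sigma}$. It is *stationary* if $\Sigma=\mathbb R^{1+d}$.

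**Theorem 3.** *For every stationary medium, almost surely $S^\varepsilon(Y;Z)\to\ell(Z-Y)$. The function $\ell$ is convex and $1$-homogeneous, and it is deterministic if the action is ergodic. On this event, for every $f$ and all data as above,*
$$w^\varepsilon(t,x)\to\min_{y\in G}\ell(t,x-y)^+ .$$
*Suppose also that $\inf r>0$ and $f\ge f_0$ as in Theorem 2(c). Then $\mathcal W=\{v:\ell(1,v)\le0\}$ is compact and convex with nonempty interior. Moreover $u^\varepsilon$ converges to the indicator of $\{(t,x):x\in G+t\mathcal W\}$, locally uniformly in $\{t>0\}$ away from the boundary of that set.*

This removes both the mixing assumption and condition (2) from [ZZ]. The next theorem shows that the conclusion fails for pushed fronts.

Let $f_0\le f_1$ be $C^1$ on $[0,1]$, positive on $(0,1)$ and zero at $0$ and $1$. Assume $f_0'(0)=f_1'(0)=1$ and $f_0(u)\le u$. Let $c^*\ge2$ be the spreading speed of $u_t=u_{xx}+f_1(u)$. Consider
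$$u_t=u_{xx}+(1-\xi(t,x))f_0(u)+\xi(t,x)f_1(u),\qquad0\le\xi\le1,\tag{6}$$
with compactly supported datum, and let $X(t)=\sup\{x:u(t,x)\ge\frac12\}$. If $c^*=2$, comparison gives $X(t)/t\to2$ for every $\xi$.

**Theorem 4.** *If $2<c_-<c_+<c^*$, there is a $\xi$ that is Lipschitz, stationary, and ergodic in space and in time separately, such that almost surely*
$$\liminf_{t\to\infty}X(t)/t\le c_-<c_+\le\limsup_{t\to\infty}X(t)/t .$$

### 2.4 Shifting habitats

Let $E\subsetneq\mathbb R^d$ be a subspace, let $\mathbf c\perp E$, and put $\Sigma=\{(t,x):x-t\mathbf c\in E\}$. The case $\dim E=d-1$ is a moving interface, and $E=\{0\}$ is a moving patch. Let $\Omega_i$ be the one or two components of the complement of $\Sigma$.

Assume that the medium is $\Sigma$-stationary. Assume also that for each $i$ there is a stationary medium $(A_i,b_i,r_i)$ such that, in $\Omega_i$:

* $(A,b)=(A_i,b_i)$ beyond some distance from $\Sigma$;
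* $r-r_i\to0$ uniformly as the distance from $\Sigma$ tends to infinity.

An example is a climate front of any profile moving over a periodic or random landscape.

Let $\ell_i$ be given by Theorem 3. Let $\ell_\Sigma(V)=\lim S^\varepsilon(0;V)$ for $V\in\Sigma\cap\{t>0\}$; this limit exists by Lemma 4. Extend these functions by $0$ at the origin and by $+\infty$ elsewhere in $\{t\le0\}$.

**Theorem 5.** *For compactly supported data, almost surely $w^\varepsilon\to W$, where $W=\ell_\Sigma^+$ on $\Sigma$ and*
$$W(Z)=\Big(\min_{Y\in\Sigma}\big[\ell_\Sigma(Y)^++\ell_i(Z-Y)\big]\Big)^+\qquad(Z\in\Omega_i).\tag{7}$$

*In particular, let $\mathcal L=\Delta$ and $r=g(\pi x-t\mathbf c)$, where $\pi$ is the orthogonal projection onto $E^\perp$ and $g$ is bounded with constant limits $r_i$ at infinity. Let $\Lambda$ be the top of the spectrum of $\Delta+g$ on $L^2(E^\perp)$. For $(1,x)\in\Omega_i$, we have $W(1,x)=0$ if and only if*
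$$|x-\tau v|^2\le4r_i(1-\tau)^2-\tau(1-\tau)\big(|v|^2-4\Lambda\big)^+\tag{8}$$
*for some $\tau\in[0,1)$ and $v\in\mathbf c+E$.*

The shapes of [TLR] are the case $\dim E=d-1$, $\Lambda=\max r_i$.

For a moving patch with limit $r_\infty>0$, put $\mu=\sqrt{\Lambda-r_\infty}$ and optimize over $\tau$. If $|\mathbf c|\le2\sqrt\Lambda$, the shape is the convex hull of $\mathbf c$ and the ball of radius $2\sqrt{r_\infty}$. If $|\mathbf c|>2\sqrt\Lambda$, the shape agrees with that ball outside $B_{2\mu}(\mathbf c)$. Inside $B_{2\mu}(\mathbf c)$ it is given by
$$\mu|x-\mathbf c|+\tfrac12\mathbf c\cdot(x-\mathbf c)\le\Lambda-|\mathbf c|^2/4,$$
so this part of the front lies on a hyperboloid with focus at the patch.

Finally, let $d=1$ and $\mathcal L=\partial_x^2$. For $\zeta\ge0$, let $R(\zeta)$ and $\underline R(\zeta)$ be the upper and lower limits of $r(t/\varepsilon,x/\varepsilon)$ as $\varepsilon\to0$ and $(t,x)\to(1,\zeta)$. Hypotheses (H2′) and (H3′) of [LNY] imply the following conditions.

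1. $\inf\underline R>0$, and $R=\underline R$ almost everywhere.
2. There are $0<c_1<\dots<c_m$, bounded functions $g_i$, and $\delta_1>0$ such that $\operatorname{ess\,sup}_{|x-c_it|<\delta_1t}|r(t,x)-g_i(x-c_it)|\to0$ as $t\to\infty$.
3. At every other $\zeta>0$, $\liminf R(\zeta')\ge R(\zeta)$ as $\zeta'\to\zeta$ from at least one side.

Put $\hat R=R$ off $\{c_i\}$. Let $\hat R(c_i)$ be the top of the spectrum of $\partial_x^2+g_i$, which is the generalized principal eigenvalue used in [LNY].

**Theorem 6 (the Lam–Nadin–Yu conjecture).** *Under conditions 1–3, for compactly supported data and $x\ge0$,*
$$\lim_{\varepsilon\to0}w^\varepsilon(t,x)=\min_{\substack{\gamma\ge0\\ \gamma(0)=0,\ \gamma(t)=x}}\ \max_{0\le\sigma\le t}\int_\sigma^t\Big[\frac{\dot\gamma(s)^2}4-\hat R\Big(\frac{\gamma(s)}s\Big)\Big]ds .$$

This is the formula of [LNY, §2.5] with time running forward.

## 3. Linear estimates

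Consider $v_t=\mathcal Lv+qv$ with $|q|\le2K$, and let $P^q$ be its solution operator. The solution of (1) satisfies such an equation, with $q=f/u$. Write $\tau=t-s$. We use three classical facts.

**(F1)** If $z\le1$ is a subsolution in $(s,t]\times B_\rho(x)$ and $z(s,\cdot)\le0$ in $B_\rho(x)$, then
$$z(t,x)\le Ce^{C\tau-\rho^2/(C\tau)}.$$
The same bound holds for $P^q_{s,t}\mathbf 1_{B_\rho(x)^c}(x)$.

**(F2)** If $v\ge0$ is a solution for times after $s-1$, then
$$v(t,x)\ge v(s,y)\,e^{-C(1+\tau+|x-y|^2/\tau)}.$$

**(F3)** For $\tau\ge1$,
$$P^q_{s,t}\mathbf 1_{B_\nu(y)}(x)\ge e^{-C_\nu(\tau+|x-y|^2/\tau)}.$$

Fact (F1) follows from Aronson's bounds [A] in divergence form, and from exponential barriers in nondivergence form. Fact (F2) is the chained Harnack inequality [AS, KS]. Fact (F3) follows from (F1) at a short time and the Harnack inequality.

We need a modulus of continuity for the logarithm of an exponentially small solution. The next lemma provides one. It is a variant of Cardaliaguet's reverse Hölder argument for Hamilton–Jacobi equations [C].

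**Lemma 1.** *Let $\phi:[t-H,t+H]\times\mathbb R^d\to\mathbb R$, $C_0\ge1$ and $\tau_0\ge0$. Suppose that whenever $s<s'$ and $\tau=s'-s\ge\tau_0$, for every $x'$:*

*(U) $\phi(s',x')\le\phi(s,y)+C_0(1+\tau+|x'-y|^2/\tau)$ for all $y$;*

*(L) $\phi(s',x')\ge\phi(s,y)+|x'-y|^2/(C_0\tau)-C_0(1+\tau)$ for some $y$.*

*Suppose also that $\phi\ge\phi(t,x)-M$ on $[t-H,t]\times\mathbb R^d$. Then for $\tau>0$ with $2\tau_0\le\tau\le H$, for $|t'-t|\le\tau/2$, and for all $x'$,*
$$\phi(t',x')\le\phi(t,x)+C\Big[1+(M+H)\Big(\frac\tau H\Big)^\alpha+\frac{|x'-x|^2}\tau\Big],$$
*where $C$ and $\alpha\in(0,1)$ depend only on $C_0$.*

*Proof.* Let $\kappa=1/(2C_0)$ and
$$\Phi(\tau)=\sup_y\big[\phi(t,x)-\phi(t-\tau,y)-\kappa|x-y|^2/\tau\big]\le M .$$
Suppose $4\tau\le H$. Fix $y$, let $Q$ be the value of the bracket, and put $I=|x-y|^2/\tau$. By (U), $I\ge Q/C_0-1-\tau$.

Apply (L) at $(t-\tau,y)$ with step $3\tau$, obtaining a point $z$. We have
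$$\kappa\frac{|x-z|^2}{4\tau}\le\frac{\kappa I}2+\frac{|y-z|^2}{4C_0\tau}.$$
The last term is absorbed by the term $|y-z|^2/(3C_0\tau)$ in (L). Testing $\Phi(4\tau)$ with $z$ therefore gives
$$\Phi(4\tau)\ge Q+\kappa I/2-C(1+\tau)\ge(1+\kappa^2)Q-C(1+\tau).$$
Define $\alpha$ by $4^\alpha=1+\kappa^2$. Then $\Phi(\tau)\le4^{-\alpha}\Phi(4\tau)+C(1+\tau)$. Iterating until $4^k\tau>H/4$ yields
$$\Phi(\tau)\le C\big[1+(M+H)(\tau/H)^\alpha\big].$$

Now take the point $y$ given by (L) at $(t,x)$ with step $\tau$. It satisfies
$$\kappa|x-y|^2/\tau\le\Phi(\tau)+C_0(1+\tau),\qquad\phi(t-\tau,y)\le\phi(t,x)+C_0(1+\tau).$$
Apply (U) from $(t-\tau,y)$ to $(t',x')$, and use $\tau\le H(\tau/H)^\alpha$. ∎

The lemma applies in two situations, with $C_0=C_0(d,K)$.

*Forward variables.* Let $v$ be a positive solution, bounded on time strips. Then $\phi=-\log v$ satisfies the two conditions with $\tau_0=0$, from one time unit after the initial time. Condition (U) is (F2). For (L), the tail bound (F1) shows that $P^q_{s,s'}[e^{|\cdot-x'|^2/(C\tau)}](x')\le Ce^{C\tau}$ for a larger $C$. Hence
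$$v(s',x')\le Ce^{C\tau}\sup_yv(s,y)\,e^{-|x'-y|^2/(C\tau)}.$$

*Source variables.* The function $\phi(\sigma,y)=a(-\sigma,y;t,x)$ satisfies the two conditions with $\tau_0=1$. Fix a lattice $\Gamma$ whose unit balls cover $\mathbb R^d$. For $\tau\ge1$ and every $y$, (F3) and (F1) give
$$e^{-C(\tau+|y-y'|^2/\tau)}\mathbf 1_{B_1(y)}\le P_{s-\tau,s}\mathbf 1_{B_1(y')}\le\sum_{z\in\Gamma}e^{C\tau-|z-y'|^2/(C\tau)}\mathbf 1_{B_1(z)}.$$
Apply $P_{s,t}$ and evaluate at $x$. The first inequality gives (U). The second gives (L), because $\sum_ze^{-|z-y'|^2/(2C\tau)}\le e^{C'\tau}$.

## 4. Proof of Theorem 1(a)

The nonlinearity enters through two comparisons:
$$u(t)\le\min\{1,P_{s,t}u(s)\},\tag{9}$$
$$u(t)\ge e^{-\psi(\delta)(t-s)}P_{s,t}\varphi\qquad\text{if }0\le\varphi\le\min\{u(s),\,\delta e^{-K(t-s)}\}.\tag{10}$$
For (10), the right side stays below $\delta$ on $[s,t]$, so it is a subsolution of (1). The main point below is that the factor $\delta e^{-Kh}$ in (10) is paid only once along a path, rather than at each step.

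*First inequality in (3).* We may assume $w\le T^2$, since otherwise $W_n\le T^2<w$. We construct a path backwards from $y_n=x$.

Suppose $k\ge2$ and $u(t_k,y_k)\ge e^{-2T^2}$. By (F1), the complement of $B_{T^2}(y_k)$ contributes at most $\frac12u(t_k,y_k)$ to $P_{t_{k-1},t_k}u(t_{k-1})(y_k)$.

Cover that ball by at most $T^C$ sets of diameter less than $\eta$. In each set choose a point where $u(t_{k-1})$ is at least half its supremum over the set. By (9), one of these points, $y_{k-1}$, satisfies
$$u(t_k,y_k)\le T^Ce^{-a_k}u(t_{k-1},y_{k-1}).$$
Since $a_j\ge-Kh$, all values of $u$ along this path exceed $e^{-T^2-KT-Cn\log T}\ge e^{-2T^2}$. So the construction continues down to $y_1$, where $u(t_1,y_1)\le e^{-a_1}$.

Multiplying these inequalities and using $u\le1$ gives $\sum_{j>k}a_j\le w+Cn\log T$ for every $k$.

*Second inequality in (3).* We may assume $W_n\le T^2$. Take any path with
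$$m:=\max_k\sum_{j>k}a_j\le T^2+1 .$$
Each $a_j$ is then at most $m+KT$.

Let $v_j$ be the linear solution defining $a_j$, so that $v_j\le e^{Kh}$ up to time $t_j$. Apply Lemma 1 to $-\log v_j$ at $(t_j,y_j)$, with $H=h/2\ge1$, $M=2T^2$ and $\tau=\eta^2$. Since $\eta^{2\alpha}=T^{-2}$, we get a constant $C_1=C_1(d,K)$ with
$$v_j(t_j,\cdot)\ge e^{-a_j-C_1}\quad\text{on }B_\eta(y_j).$$

Define
$$\theta_k=\delta\exp\Big(-Kh-k\big(C_1+h\psi(\delta)\big)+\sum_{j>k}a_j-m\Big),\qquad0\le k\le n .$$
By the definition of $m$, we have $\theta_k\le\delta e^{-Kh}$ for every $k$. Apply (10) first with $\varphi=\theta_0u_0$, and then successively with $\varphi=\theta_k\mathbf 1_{B_\eta(y_k)}$. By induction, $u(t_k,\cdot)\ge\theta_k$ on $B_\eta(y_k)$.

Taking $k=n$ and minimizing over paths proves (3). The choice $\delta=e^{-\sqrt T}$ gives (4). ∎

## 5. Proof of Theorem 2

### Compactness

By (F1) and (F3), $S^\varepsilon$ is locally bounded. Apply Lemma 1 in the forward and source variables, with $H$ and $M$ of order $1/\varepsilon$. Choosing $\tau=2(\varepsilon+|X-X'|)/\varepsilon$ for nearby arguments $X,X'$ gives
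$$|S^\varepsilon(X)-S^\varepsilon(X')|\le C_Q(\varepsilon+|X-X'|)^\alpha\tag{11}$$
on each compact set $Q\subset\{s<t\}$. This holds for small $\varepsilon$, uniformly over all media, and proves (a).

Any limit $S$ satisfies, with $\tau=t-s$,
$$|x-y|^2/(C\tau)-C\tau\le S(s,y;t,x)\le C(\tau+|x-y|^2/\tau).\tag{12}$$

The function $\bar a(s,y;t,x)=\sup_{x'\in B_1(x)}a(s,y;t,x')$ is subadditive, by positivity of $P$. By (11) it has the same scaling limit as $a$. Hence
$$S(Y;Z)\le S(Y;Y')+S(Y';Z)\tag{13}$$
whenever the three points are ordered in time.

Finally, let $|v|,|v'|\le V$ and $0<|v-v'|\le1$. Lemma 1 with $H=h/(2\varepsilon)$, $M=C_VH$ and $\tau=|v-v'|H$ gives
$$|S(t,x;t+h,x+hv)-S(t,x;t+h,x+hv')|\le C_V\,h\,|v-v'|^\alpha.\tag{14}$$

**Lemma 2.** *For $\gamma\in H^1$ put $F(s,t)=S(s,\gamma(s);t,\gamma(t))$. Then*
$$\int_s^tL(\sigma,\gamma,\dot\gamma)\,d\sigma=\mathcal A(s,t):=\sup\sum_jF(s_{j-1},s_j),$$
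*where the supremum is over partitions of $[s,t]$.*

*Proof.* By (13), refining a partition increases the sum, so $\mathcal A$ is additive. By (12), $|\mathcal A(s,t)|\le C\int_s^t(1+|\dot\gamma|^2)$. Thus $\mathcal A(s,t)=\int_s^t\mu$ for some integrable $\mu$.

The defect $D=\mathcal A-F$ is nonnegative and superadditive. For each $\delta>0$ there is a partition with total defect below $\delta$.

For $\lambda>0$, let $N_\lambda$ be the set of $\sigma$ with $\limsup_{h\downarrow0}D(\sigma,\sigma+h)/h>\lambda$. By Vitali's theorem, almost all of $N_\lambda$ is covered by disjoint intervals, each inside a cell of that partition and with defect exceeding $\lambda$ times its length. Superadditivity gives $\lambda|N_\lambda|\le\delta$. So $N_\lambda$ is null.

Therefore $F(\sigma,\sigma+h)/h\to\mu(\sigma)$ almost everywhere. At points where $\gamma$ is differentiable, (14) identifies this limit with $L(\sigma,\gamma,\dot\gamma)$. ∎

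### Proof of (b)

By (F1), (F3) and Lemma 1, $w^\varepsilon$ is also locally bounded and asymptotically equicontinuous. Let $w\ge0$ be any subsequential limit. It suffices to show that $w=W$. We use three properties of $w$.

First, (F1) and (F3) give
$$\frac{\operatorname{dist}(x,G)^2}{Ct}-Ct\le w(t,x)\le C_\nu\Big(t+\frac{\operatorname{dist}(x,G)^2}t\Big).\tag{15}$$

Second, for $0<s<t$ and every $x$,
$$w(t,x)\ge w(s,y)+S(s,y;t,x)\quad\text{for some }y.\tag{16}$$
To see this, bound the right side of (9) by a sum over the unit balls centred on $\Gamma$. For large $\rho$, (F1) shows that the balls at distance more than $\rho/\varepsilon$ from $x/\varepsilon$ are negligible compared with $u^\varepsilon(t,x)$. Only $O(\varepsilon^{-d})$ balls remain, and the largest term gives (16).

Third, apply (10) to a multiple of $\mathbf 1_{B_1(y/\varepsilon)}$. Letting $\varepsilon\to0$ and then $\delta\to0$ gives
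$$w(t,x)\le\max\{w(s,y),K(t-s)\}+S(s,y;t,x)\quad\text{for all }y.\tag{17}$$

*Proof that $w\le W$.* Let $\gamma$ be admissible in (5), and put $h=t/n$ and $t_j=jh$. Iterating (17) gives
$$w(t,x)\le\max\{w(h,\gamma(h)),Kh\}+\max_{1\le k\le n}\sum_{j>k}F(t_{j-1},t_j).$$
The last term is at most $\max_\sigma\mathcal A(\sigma,t)$. By (15), $w(h,\gamma(h))\le C_\nu\big(h+\int_0^h|\dot\gamma|^2\big)$, which tends to $0$ as $n\to\infty$.

*Proof that $w\ge W$.* Starting from $y_n=x$, use (16) to choose $y_{n-1},\dots,y_1$ with
$$S(t_{j-1},y_{j-1};t_j,y_j)\le w(t_j,y_j)-w(t_{j-1},y_{j-1}).$$
Sum these inequalities and use (12). Both $\sum|y_j-y_{j-1}|^2/h$ and $w(h,y_1)$ are then bounded independently of $n$. By (15), $\operatorname{dist}(y_1,G)\to0$.

The piecewise linear interpolants, taken constant on $[0,h]$, are bounded in $H^1$. A subsequence converges uniformly to an admissible path $\gamma$. By (13) and continuity,
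$$F(s,s')\le w(s',\gamma(s'))-w(s,\gamma(s))\qquad(0<s<s'\le t).$$
Since $w\ge0$, this gives $\mathcal A(\sigma,t)\le w(t,x)$ for all $\sigma>0$, and by continuity also for $\sigma=0$. Hence $W\le w$, and $\gamma$ attains the minimum. ∎

### Proof of (c)

Work in unscaled variables inside $U/\varepsilon$. There $e^{r_0(t-s)}-P_{s,t}\mathbf 1_{B_\rho(x)}$ is a subsolution of the linear equation. So (F1) gives $P_{s,s+1}\mathbf 1_{B_\rho(x)}(x)\ge e^{3r_0/4}$ for a large fixed $\rho$.

Choose $\delta$ with $\psi(\delta)\le r_0/4$ and put $\delta_0=\delta e^{-K}$. By (10),
$$u(s+1,x)\ge e^{r_0/2}\min\Big\{\delta_0,\ \inf_{B_\rho(x)}u(s)\Big\}.$$
Iterating $n$ times,
$$u(t,x)\ge\min\Big\{\delta_0,\ e^{nr_0/2}\inf_{B_{n\rho}(x)}u(t-n)\Big\}.$$
Take $n=\lfloor\lambda/\varepsilon\rfloor$ with $\lambda>0$ small. The infimum is $e^{-o(1/\varepsilon)}$ by (b). Hence $u^\varepsilon\ge\delta_0$ eventually on each compact subset of $U$.

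For the last claim, multiply $f_0$ by a small constant so that it is $K$-Lipschitz. Let $\theta'=f_0(\theta)$ with $\theta(0)=\delta_0$, so that $\theta\to1$. The function $\theta(t-s)-u$ is a subsolution of a linear equation with $|q|\le K$. Fact (F1), on balls of radius $\lambda/\varepsilon$, gives $u^\varepsilon\ge\theta(\tau)-o(1)$ locally in $U$ for each fixed $\tau$. ∎

## 6. Proofs of Theorems 3, 5 and 6

**Lemma 3 (locality).** *Suppose the actions of two families of media converge along a sequence, with Lagrangians $L$ and $\tilde L$. Let $U$ be open. If $(A,b)=(\tilde A,\tilde b)$ and $r\le\tilde r+\delta$ on $U/\varepsilon$ for small $\varepsilon$, then $L\ge\tilde L-\delta$ on $U\times\mathbb R^d$.*

*Proof.* Fix $(t,x)\in U$ and $v$. Choose $\rho$ such that $Q=[t,t+h]\times B_\rho(x+hv)\subset U$ for all small $h$. Let $z,\tilde z$ be the two linear solutions started at time $t/\varepsilon$ from $\mathbf 1_{B_1(x/\varepsilon)}$, which we may approximate from below by continuous data.

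In $Q/\varepsilon$, the function $z-e^{\delta(\cdot-t/\varepsilon)}\tilde z$ is a subsolution. It vanishes initially and is at most $e^{Kh/\varepsilon}$. So (F1) gives, at the argument $(t,x;t+h,x+hv)$,
$$S\ge\min\{\tilde S-\delta h,\ \rho^2/(Ch)-Ch\}.$$
Divide by $h$ and let $h\to0$. ∎

**Lemma 4.** *Let the medium be $\Sigma$-stationary, with $\Sigma\not\subset\{t=0\}$. Almost surely, $S^\varepsilon(Z;Z+V)\to\ell_\Sigma(V)$ for all $Z\in\Sigma$ and $V\in\Sigma\cap\{t>0\}$. The limit is convex, $1$-homogeneous and invariant under $\mathsf T$.*

*Proof.* For $V=(1,v)\in\Sigma$, the array $\bar a(mV;nV)$ is stationary, subadditive and bounded in absolute value by $C_V(n-m)$. By Kingman's theorem, $\bar a(0;nV)/n$ converges almost surely.

Apply this to a countable dense set of $v$ and use (11). Almost surely, $S^\varepsilon(0;V)\to\ell_\Sigma(V)$ for all $V$, and the limit is homogeneous. By (11), it is unchanged by any fixed shift of the medium along $\Sigma$.

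To move the base point we use a standard argument from [KRV]. Fix $V$ and $\delta>0$. Let $\mathcal O_k$ be the event that $|S^\varepsilon(0;V)-\ell_\Sigma(V)|\le\delta$ for all rational $\varepsilon\le1/k$. These events increase to a set of full measure. By the multiparameter ergodic theorem, the set $\{Y\in\Sigma:\mathsf T_Y\omega\in\mathcal O_k\}$ has a density in large balls. This density is the conditional probability of $\mathcal O_k$ given the invariant sets, so it tends to $1$ almost surely as $k\to\infty$.

Fix $Z\in\Sigma$ and $\rho>0$, and take $k$ large. For all small $\varepsilon$, the set above contains a point $Z'/\varepsilon$ with $|Z'-Z|<\rho$. For small rational $\varepsilon$ we then have $|S^\varepsilon(Z';Z'+V)-\ell_\Sigma(V)|\le\delta$. Now use (11), letting $\rho,\delta\to0$ and letting $V$ range over a countable dense set. This gives the stated convergence.

Convexity follows from (13) and homogeneity. ∎

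**Proof of Theorem 3.** By Lemma 4, $L(t,x,v)=\ell(1,v)$. For a path from $y$ to $x$, the maximum in (5) is at least $\ell(t,x-y)^+$, by Jensen's inequality. The straight path attains this value.

The set $\mathcal W$ is convex, and it is compact by (12). If $r\ge r_0>0$, then $P_{0,t}1\ge e^{r_0t}$. The lattice decomposition used for (16) then gives a $v$ with $\ell(1,v)\le-r_0$. So $\mathcal W$ has nonempty interior. Now apply Theorem 2(c). ∎

**Proof of Theorem 5.** Take any subsequential limit $S$. By Lemma 4, $S(Y;Y')=\ell_\Sigma(Y'-Y)$ for $Y,Y'\in\Sigma$. By Lemma 3, applied in both directions, $L(t,x,v)=\ell_i(1,v)$ in $\Omega_i$.

Let $Z\in\Omega_i$. Consider the path that runs straight from $0$ to $Y\in\Sigma$ and then straight to $Z$. Its value in (5) is
$$\max\{0,\ \ell_i(Z-Y),\ \ell_i(Z-Y)+\ell_\Sigma(Y)\}=\big(\ell_\Sigma(Y)^++\ell_i(Z-Y)\big)^+ .$$

For an arbitrary path, let $Y$ be its last point in $\Sigma$. The action after $Y$ is at least $\ell_i(Z-Y)$, by Jensen's inequality. The action before $Y$ is at least $\ell_\Sigma(Y)$, by Lemma 2. This proves (7). The case $Z\in\Sigma$ is the same with $Y=Z$. The result does not depend on the subsequence.

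For the explicit case, let $v\in\mathbf c+E$ and $\mathcal H=\Delta+g\circ\pi$. The top of the spectrum of $\mathcal H$ on $L^2(\mathbb R^d)$ is $\Lambda$. In the frame $z=x-tv$, conjugation by $e^{-v\cdot z/2}$ gives
$$P_{0,t}\mathbf 1_{B_1}(tv)=e^{-t|v|^2/4}\,e^{t\mathcal H}\big[e^{v\cdot z/2}\mathbf 1_{B_1}\big](0).$$

The last factor is at most $C_ve^{\Lambda t}$, by the spectral theorem and the $L^2\to L^\infty$ bound at time one. For any $0\le\chi\in C_c^\infty$ with $\|\chi\|_2=1$, it is at least
$$c_{\chi,v}\langle\chi,e^{(t-2)\mathcal H}\chi\rangle\ge c_{\chi,v}\,e^{(t-2)\langle\chi,\mathcal H\chi\rangle},$$
by positivity of the kernel and Jensen's inequality. Taking the supremum over $\chi$, we obtain, for every bounded $g$,
$$\ell_\Sigma(1,v)=|v|^2/4-\Lambda.\tag{18}$$
Also $\ell_i(1,v)=|v|^2/4-r_i$. Substituting $Y=(\tau,\tau v)$ in (7) gives (8). ∎

**Proof of Theorem 6.** Take any subsequential limit $S$, and let $N$ be the null set $\{R\ne\underline R\}\cup\{c_i\}$. Lemma 3, with constant comparison media, gives
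$$v^2/4-R(\zeta)\le L(s,s\zeta,v)\le v^2/4-\underline R(\zeta)\qquad(\zeta\ge0).\tag{19}$$

We claim that, for $\zeta>0$,
$$L(s,s\zeta,v)=v^2/4-\hat R(\zeta)\qquad\text{if }\zeta\notin N\text{ or }v=\zeta.\tag{20}$$
For $\zeta\notin N$ this is (19). For $v=\zeta=c_i$ it follows from Lemma 3 and (18).

For any other $v=\zeta\in N$, condition 3 gives $\zeta_k\notin N$ with $\zeta_k\to\zeta$ and $\liminf R(\zeta_k)\ge R(\zeta)$. By Lemma 2,
$$S(s,s\zeta_k;s',s'\zeta_k)\le(s'-s)\big(\zeta_k^2/4-R(\zeta_k)\big).$$
Continuity of $S$ gives "$\le$" in (20), and (19) gives "$\ge$".

Now let $\gamma\in H^1$ and $\zeta(s)=\gamma(s)/s$. Since $N$ is null, $\dot\zeta=0$ almost everywhere on $\{\zeta\in N\}$; that is, $\dot\gamma=\zeta$ there. So (20) applies at almost every time at which $\gamma>0$.

Finally, both $L(s,0,0)$ and $-\hat R(0)$ are negative. Hence replacing a path by $0$ up to its last zero increases neither the maximum in (5) nor the maximum in Theorem 6. The modified path is nonnegative, because $x\ge0$. For it, both maxima may be taken over times from the last zero onward, where the integrands agree. So the two min–max values coincide. ∎

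## 7. The two counterexamples

### Proof of Theorem 4

We use a hierarchy of strips in which larger scales overwrite smaller ones. This idea comes from Ziliotto's counterexample for nonconvex Hamilton–Jacobi equations [Zi].

Since $c_+<c^*$, [AW, Lemma 4.3] gives $\theta\in(\frac12,1)$ and a decreasing solution of $q''+c_+q'+f_1(q)=0$ on some interval $[0,z_*]$, with
$$q(0)=\theta,\qquad q'(0)=0,\qquad q(z_*)=0 .$$
Extend $q$ by $\theta$ on the left and by $0$ on the right. Choose $\rho\ge z_*$ such that $f_1(u)\le(c_--1)u$ for $u\le e^{-\rho}$.

Let $c_k=c_-$ for odd $k$ and $c_k=c_+$ for even $k$. Choose periods $p_k\ge1$ with $p_k\ge k^4p_{k-1}$, such that each of the families $(1/p_k)$ and $(c_k/p_k)$ is rationally independent. Let $\omega_k$ be independent and uniform on $\mathbb R/p_k\mathbb Z$, and put
$$\chi_k(t,x)=\min\big\{1,\ \big(\rho+1-\operatorname{dist}(x-c_kt-\omega_k,\,p_k\mathbb Z)\big)^+\big\}.$$
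Starting from $\xi_0=0$, define
$$\xi_k=\min(\xi_{k-1},1-\chi_k)\quad(k\text{ odd}),\qquad\xi_k=\max(\xi_{k-1},\chi_k)\quad(k\text{ even}).$$
Let $\xi=\limsup\xi_k$. This field is Lipschitz and stationary. Space shifts and time shifts act as linear flows on the infinite torus with rationally independent frequencies, so each is ergodic.

By Borel–Cantelli, almost surely $\operatorname{dist}(\omega_j,p_j\mathbb Z)\ge p_j/j^2\ge j^2p_{j-1}$ for all large $j$. Put $T_k=kp_k$. For large $k$, every $\chi_j$ with $j>k$ then vanishes on the box
$$\{0\le t\le T_k,\ |x|\le(c_++3)T_k\}.$$
So $\xi=\xi_k$ on this box.

*Odd $k$.* Take $z_k\equiv\omega_k$ in $[p_k,2p_k)$ and let $z=x-c_-t-z_k$. Then $\xi=0$ for $0\le z\le\rho$ and $t\le T_k$. Consequently $\min(1,e^{-z})$ is a supersolution of (6) up to time $T_k$: use $f_0(u)\le u$ for $z\le\rho$, and the choice of $\rho$ for $z\ge\rho$. For large $k$ it lies above $u_0$. Hence $X(T_k)\le c_-T_k+2p_k+\log2$.

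*Even $k$.* Take $z_k\equiv\omega_k$ in $(-2p_k,-p_k]$. The function $q(x-c_+t-z_k)$ is a subsolution up to time $T_k$, because $\xi=1$ wherever it is nonconstant. It vanishes on $x\ge0$ at time $s_k=(|z_k|-\rho)/c_+$, and $s_k\to\infty$.

Comparison with the equation with reaction $f_0$ gives $u(t,0)\to1$. So for large $k$, $u(t,0)\ge\theta$ for all $t\ge s_k$. Comparison on $x\ge0$ now gives $X(T_k)\ge c_+T_k-2p_k$.

Since $p_k/T_k\to0$, the theorem follows. ∎

### Proof of Theorem 1(b)

We build two diffusions that return to the origin $h$ times and choose a side after each return. Their kernels are comparable, but the nonlinearity penalizes every excursion to the right.

*The diffusions.* We choose $\delta$ small, then $\rho$ large, then an integer $h$ large. Let $T=4h^2$. Put $\Psi(s,x)=\chi(s)\Psi_0(x)$, where $0\le\chi\in C_c^\infty(0,1)$ has integral $1$, and $\Psi_0\in C_c^\infty(-6\rho,6\rho)$ equals $-(x-2\rho)^2$ on $[-5\rho,5\rho]$. Define
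$$\beta^0(s,x)=\begin{cases}0,&0\le s\le1,\\ \operatorname{sgn}x,&1<s\le h,\\ -\operatorname{sgn}x,&h<s<4h.\end{cases}$$
Extend $\Psi$ and $\beta^0$ with period $4h$ in $s$. Set $\Psi^\pm(s,x)=\Psi(s,\pm x)$ and $\beta^\pm=\beta^0+2\partial_x\Psi^\pm$. For $i\in\{0,+,-\}$, let
$$dX^i=\beta^i(s,X^i)\,ds+\sqrt2\,dB .$$

During $(1,h]$ and $(h,4h)$, $|X^i|$ is a reflected Brownian motion with drift $+1$ and $-1$ respectively. This gives two estimates for one period.

(i) *If $|X^i|\le h$ at some given time in $[0,1]$, then $\mathbb P(|X^i_{4h}|>h)\le e^{-c_0h}$ with an absolute $c_0>0$. Also $\mathbb P(|X^i_s|>\rho)\le\delta$ for $s=4h-1$ and for $s=4h$.*

Indeed, outside an event of exponentially small probability, $|X^i_h|\le5h/2$ and the process hits $0$ between times $h$ and $4h-1$. After that, $|X^i|$ is stochastically dominated by its stationary exponential law.

(ii) *If $|X^\pm_0|\le\rho$, then with probability at least $1-\delta$ we have $\pm X^\pm_h\ge h/2$, and $\pm X^\pm_s>-\delta h$ for all $s\le4h$.*

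Indeed, the first phase brings $\pm X^\pm$ into $[\rho,4\rho]$ with probability tending to $1$ as $\rho\to\infty$. From there, the probability of hitting $0$ before time $h$ is at most $e^{-\rho}$. After hitting $0$ in the last phase, the process stays within $O(\log h)$ of the origin with probability tending to $1$.

*The kernels are comparable.* Let $p^i$ be the transition densities. Conjugation by $e^{\Psi^\pm}$ shows that $p^\pm$ agrees, up to bounded factors, with the Feynman–Kac kernel $p^q$ of $X^0$ for the potential
$$q=-\big(\Psi^\pm_s+\Psi^\pm_{xx}+(\Psi_x^\pm)^2\big).$$
This potential is bounded and supported in the cells $[4hk,4hk+1]\times[-6\rho,6\rho]$.

Between two points of one cell, $p^q\asymp p^0$ because $q$ is bounded. Between different cells, both kernels are of order $1$, by (i) and the Gaussian bounds for times in $[1,2]$. Duhamel's formula, applied twice, reads
$$p^q=p^0+p^0qp^0+p^0qp^qqp^0,$$
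where products denote space-time integrals. The Chapman–Kolmogorov identity then gives $p^q\le CT^2p^0$. Exchanging the roles of the two kernels gives $p^0\le CT^2p^q$. Hence $p^\pm\le CT^4p^\mp$.

*The solutions differ.* Write $\beta=\beta^\pm(T-t,x)$ and $K=\|\beta\|_\infty+2$, which does not depend on $h$. Let $u^\pm$ solve
$$u_t=u_{xx}+(\beta-2)u_x+(1-\beta)u-Ku^2,\qquad\mathbf 1_{[-\rho,\rho]}\le u_0\le\mathbf 1_{[-2\rho,2\rho]} .$$
Then $v=e^{-x}u$ solves $v_t=v_{xx}+\beta v_x-Ke^xv^2$. So $P^\pm$ are the kernels $p^\pm$ conjugated by the same function $e^x$, and they are comparable as claimed. Also $v\le\min(e^{-x},e^{2\rho})$.

For the sign $+$, stop the submartingale $v(T-s,X^+_s)$ when $X^+$ reaches $h/2$. By (i) and (ii), a pair of periods that starts with $|X^+|\le h$ misses this level with probability at most $2\delta$. Therefore
$$u^+(T,0)\le e^{-h/2}+e^{2\rho}\big[(2\delta)^{\lfloor h/2\rfloor}+he^{-c_0h}\big]\le e^{-c_1h}$$
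for large $h$, with an absolute $c_1>0$.

For the sign $-$, let $z$ solve $z_t=z_{xx}+\beta z_x$ on $x<\delta h$, with zero boundary value and datum $\mathbf 1_{[-\rho,\rho]}$. Then $T^{-1}e^{-\delta h-Kt/T}z$ is a subsolution for $v$, and it lies below $v$ initially when $h$ is large. By (i) and (ii), $z(T,0)\ge(1-2\delta)^h$. Hence $u^-(T,0)\ge e^{-4\delta h}$ for large $h$.

Choose $\delta\le c_1/8$. Since $h=\sqrt T/2$, the proof is complete. ∎

## References

[A] D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).

[AS] D. G. Aronson, J. Serrin, Local behavior of solutions of quasilinear parabolic equations, *Arch. Rational Mech. Anal.* 25 (1967).

[AW] D. G. Aronson, H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, *Adv. Math.* 30 (1978).

[BC] G. Barles, E. Chasseigne, An illustrated guide of the modern approaches of Hamilton–Jacobi equations and control problems with discontinuities, arXiv:1812.09197.

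[BHN] H. Berestycki, F. Hamel, G. Nadin, Asymptotic spreading in heterogeneous diffusive excitable media, *J. Funct. Anal.* 255 (2008).

[BN] H. Berestycki, G. Nadin, Asymptotic spreading for general heterogeneous Fisher–KPP type equations, *Mem. Amer. Math. Soc.* 280 (2022).

[C] P. Cardaliaguet, A note on the regularity of solutions of Hamilton–Jacobi equations with superlinear growth in the gradient variable, *ESAIM Control Optim. Calc. Var.* 15 (2009).

[ES] L. C. Evans, P. E. Souganidis, A PDE approach to geometric optics for certain semilinear parabolic equations, *Indiana Univ. Math. J.* 38 (1989).

[F] M. Freidlin, Limit theorems for large deviations and reaction-diffusion equations, *Ann. Probab.* 13 (1985); Coupled reaction-diffusion equations, *Ann. Probab.* 19 (1991).

[GGM] T. Giletti, L. Girardin, H. Matano, Spreading properties of the Fisher–KPP equation when the intrinsic growth rate is maximal in a moving patch of bounded size, preprint (2024).

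[KRV] E. Kosygina, F. Rezakhanlou, S. R. S. Varadhan, Stochastic homogenization of Hamilton–Jacobi–Bellman equations, *Comm. Pure Appl. Math.* 59 (2006).

[KS] N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, *Math. USSR Izv.* 16 (1981).

[KV] E. Kosygina, S. R. S. Varadhan, Homogenization of Hamilton–Jacobi–Bellman equations with respect to time-space shifts in a stationary ergodic medium, *Comm. Pure Appl. Math.* 61 (2008).

[LNY] K.-Y. Lam, G. Nadin, X. Yu, Asymptotic spreading of KPP reactive fronts in heterogeneous shifting environments II: Flux-limited solutions, arXiv:2410.14007.

[LWY] K.-Y. Lam, C.-H. Wu, X. Yu, Invasion fronts in shifting habitats and competition systems: A Hamilton–Jacobi approach and nonlocal effects, arXiv:2607.29001.

[NX] J. Nolen, J. Xin, Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 26 (2009).

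[TLR] W. Tao, W.-T. Li, S. Ruan, The geometry of anisotropic propagation for multidimensional reaction-diffusion equations in shifting habitats: A zero-sum stopping game approach, arXiv preprint (November 2026).

[Z1] A. Zlatoš, Virtual linearity for KPP reaction-diffusion equations, arXiv:2202.07743.

[Z2] A. Zlatoš, Homogenization for time-periodic KPP reactions, arXiv:2203.15962.

[Zi] B. Ziliotto, Stochastic homogenization of nonconvex Hamilton–Jacobi equations: a counterexample, *Comm. Pure Appl. Math.* 70 (2017).

[ZZ] Y. P. Zhang, A. Zlatoš, Homogenization for space-time-dependent KPP reaction-diffusion equations and G-equations, arXiv:2202.08254.
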